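\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\SF}{\mathrm{SF}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Compactifying the moduli space of hyperk\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

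\begin{abstract}
Given a compact irreducible hyperk\"ahler manifold of any dimension with $b_2\geq 7$, we prove that its hyperk\"ahler metrics of unit diameter extend continuously, in the measured Gromov-Hausdorff topology, to the maximal Satake compactification of the period space, and we describe the limits on each boundary stratum. This establishes a form of the Odaka-Oshima conjecture in all dimensions. The adjoint Satake compactification, which suffices for $K3$ surfaces, is too small in higher dimensions. This follows from an example: for every $n$, manifolds of $K3^{[n]}$ type can collapse to an interval.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact irreducible hyperk\"ahler manifold of real dimension $4n$, with a fixed deformation class of complex structures. The lattice $\Lambda=H^2(M,\Z)$ carries the Beauville-Bogomolov-Fujiki form $q$, of signature $(3,b_2-3)$. The three K\"ahler classes of a hyperk\"ahler metric span a positive $3$-plane $P\subset\Lambda_\R$, called its \emph{period}. By Yau's theorem and the Torelli theorem \cite{Ve,AV}, the metrics are parametrized, up to scale and isotopy, by a dense open subset $\Gr^\circ$ of the symmetric space $\Gr$ of positive $3$-planes. The monodromy group $\Gamma$ is arithmetic. Rescaling each metric to have diameter one, and its volume to be a probability measure, we obtain a map
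$$\Phi:\Gamma\backslash\Gr^\circ\to\{\text{compact metric measure spaces}\},$$
whose image is precompact by Gromov's theorem. We want to find the closure of this image, and to read off the limit of a sequence of metrics from its periods. The expected answer is due to Odaka-Oshima \cite{OO1,OO}:

\begin{conjecture}\label{con}
The map $\Phi$ extends continuously, for the Gromov-Hausdorff topology, to a Satake compactification of $\Gamma\backslash\Gr$.
\end{conjecture}

For $K3$ surfaces they formulated this with the compactification attached to the adjoint representation, and they proposed that the same picture holds in higher dimensions \cite[Chapter 8]{OO}. The $K3$ case is now understood. After Gross-Wilson \cite{GW} and Gross-Tosatti-Zhang \cite{GTZ,GTZ2}, continuity along the largest boundary stratum was proved in \cite{OO}. Sun-Zhang \cite{SZ} classified the collapsed limits, and Ouyang-Tian \cite{OT} proved the conjecture. The last two works rest on the Cheeger-Tian regularity theory for Einstein $4$-manifolds.

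In higher dimensions, Tosatti-Zhang \cite{TZ} proved that if the fibers of a \emph{fixed} Lagrangian fibration over $\CP^n$ are shrunk, then the metrics converge to a special K\"ahler metric whose completion is homeomorphic to $\CP^n$ (see \cite{STZ,Sz} for general Calabi-Yau fibrations). This treats certain rays going to one boundary stratum. The noncollapsed limits of polarized manifolds were treated in \cite{OO}.

Our main result covers all sequences. Its hypothesis holds for every known deformation type.

\begin{theorem}\label{main}
If $b_2\geq 7$, then $\Phi$ extends to a map on the maximal Satake compactification of $\Gamma\backslash\Gr$ which is continuous for the measured Gromov-Hausdorff topology.
\end{theorem}

A boundary point of this compactification is given, modulo $\Gamma$, by three pieces of data: a flag of rational isotropic subspaces of $\Lambda_\R$, with largest member $W$; a Euclidean structure up to scale on each graded piece of the flag; and a maximal positive subspace of $W^\perp/W$. Let $J\subset\{1,2,3\}$ be the set of dimensions in the flag. By the dimension of a Ricci limit space we mean the integer $k$ such that almost all of its tangent cones are $\R^k$ \cite{CN}.

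\begin{theorem}\label{strata}
Let $X$ be the space attached by Theorem \ref{main} to a boundary point.
\begin{itemize}
\item[(a)] If $J=\{1\}$, then $X$ is $\CP^n$ with the special K\"ahler metric of a Lagrangian fibration.
\item[(b)] If $\dim W=2$, then $X$ has dimension $n$, and depends only on $W$ and on the positive line in $W^\perp/W$.
\item[(c)] Every rational isotropic $3$-space $W$ is of one of two kinds. If $W$ is of the first kind, then $X$ is a flat orbifold, of dimension $3n$ if $J=\{3\}$, of dimension $2n$ if $J=\{1,3\}$, and of dimension $n$ if $2\in J$. If $W$ is of the second kind, then $X=X_W$ depends only on $W$, and has dimension at most $n$.
\end{itemize}
\end{theorem}

The kinds are distinguished by the growth of the diameter. If the volume is fixed and the Hodge norm on $W$ is scaled by $1/t$, then the squared diameter grows like $t$ for the first kind, and like $t^3$ for the second. For $K3$ surfaces the two kinds give $T^3/\{\pm1\}$ and the interval \cite{OT}. Symmetric products of these suggest that $X_W$ should always have dimension $n$. This is false:

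\begin{theorem}\label{interval}
For every $n\geq2$ there is a sequence of hyperk\"ahler metrics on manifolds of $K3^{[n]}$ type which converges to an interval. Consequently, for this deformation type $\Phi$ has no Gromov-Hausdorff continuous extension to the adjoint Satake compactification.
\end{theorem}

The period of a polarized manifold contains a fixed integral class. Only (a) and (b) can then occur, and the positive line in (b) is the polarization. Thus Theorem \ref{main} gives the continuity predicted in the polarized case by \cite[Conjecture 6.1]{OO1}. That conjecture also predicts that the spaces in (b) are homeomorphic to balls, which we do not prove. Nor do we identify $X_W$ in general, or decide the kind of $W$ from the lattice.

The proofs use the recent solutions of the hyperk\"ahler SYZ conjecture and of the conjecture that the base of a Lagrangian fibration is $\CP^n$. We state what we need as Theorem \ref{syz}. For the known deformation types it was available earlier.

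The main new ingredient is an integral estimate, uniform in the complex structure, which compares the hyperk\"ahler metric on a Lagrangian fibration with a semi-flat metric (Theorem \ref{semiflat}). Far out in a cusp, $M$ carries several Lagrangian fibrations, each holomorphic for a different complex structure. We move through the cusp by shrinking their fibers one at a time. At each step both metrics are close to one and the same special K\"ahler base, so no regularity theory for collapsed Einstein metrics is needed.

The paper is organized as follows. In section \ref{sectgh} we reduce Theorems \ref{main} and \ref{strata} to three propositions. The first two are proved in section \ref{sectfib}, together with the semi-flat estimate. The third, which produces the flat orbifolds, is proved in section \ref{sectflat}. Section \ref{sectint} contains the proof of Theorem \ref{interval}.

\section{Gromov-Hausdorff limits and periods}\label{sectgh}

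\subsection{Lagrangian fibrations near the cusps}
We scale every metric $g$ so that its three K\"ahler classes are $q$-orthonormal. By the Fujiki relation $\int_M\alpha^{2n}=c_Mq(\alpha)^n$ this fixes the volume. We write $m$ for the normalized volume measure. If $\alpha^+$ is the projection of $\alpha\in\Lambda_\R$ to $P$, then the Hodge norm $\|\alpha\|^2=2q(\alpha^+)-q(\alpha)$ is comparable to the squared $L^2(m)$ norm of the harmonic representative. For isotropic $e$ we put $|e|=q(e^+)^{1/2}=\|e\|/\sqrt2$. The symbols $\lesssim$ and $\approx$ hide constants which depend only on the deformation class and on data that have been fixed.

By \cite{AV,AV2}, $\Gr^\circ$ consists of the planes which are not orthogonal to any MBM class. These are certain integral classes of negative, bounded square, and those of type $(1,1)$ cut out the K\"ahler cone. In particular $\Gr\setminus\Gr^\circ$ is a locally finite union of submanifolds of codimension $3$.

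\begin{theorem}\label{syz}
If $e\in\Lambda$ is a primitive nef isotropic class for some complex structure on $M$, then there is a holomorphic Lagrangian fibration $f:M\to\CP^n$ with $f^*c_1(\mathcal O(1))=e$.
\end{theorem}

Semiampleness of $e$ is proved in \cite{EM,OA1}. For projective $M$, the base is $\CP^n$ by \cite{OA2} (see also \cite{Ki2}), and $f^*\mathcal O(1)$ is primitive by \cite{KV} and \cite{Ki}. The general case follows by a degenerate twistor deformation. This keeps the map $f$, the base and the fibers, and replaces the holomorphic symplectic form $\Omega$ by $\Omega+tf^*\omega_B$, where $\omega_B$ is a K\"ahler form on the base. All these deformations are K\"ahler \cite{SV}, and some are projective. For the known deformation types see \cite{HM}.

Given $P\in\Gr$ and an isotropic $e\neq0$, complete $\omega=e^+/|e|$ to an oriented orthonormal basis $\omega,\omega_J,\omega_K$ of $P$, and put $\Omega=\omega_J+i\omega_K$. If $P\in\Gr^\circ$, let $I_e$ be the complex structure with K\"ahler class $\omega$. The \emph{$e$-flow} of $P$ is the family
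$$P_\lambda=\langle\omega+te,\omega_J,\omega_K\rangle,\qquad\lambda^2=1+2t|e|,\quad t\geq0.$$
It divides $|e|$ by $\lambda$. It is a geodesic ray whose endpoint depends only on $e$, so the distance between two $e$-flows is nonincreasing in $\lambda$. The next lemma is a variant of \cite[Claim 4.18]{OO}.

\begin{lemma}\label{nef}
There is $\ve_0>0$ such that, if $P\in\Gr^\circ$ and $e\in\Lambda$ is isotropic with $0<|e|<\ve_0$, then $e$ is nef for $I_e$.
\end{lemma}
\begin{proof}
Otherwise the ray $\omega+te$ leaves the K\"ahler cone, so some $P_\lambda$ is orthogonal to an MBM class $z$ with $q(z,e)\neq0$. For the Hodge norm of $P_\lambda$ we have $\|z\|^2=-q(z)\lesssim1$. Hence $1\leq|q(z,e)|\lesssim|e|/\lambda$, which is impossible for small $\ve_0$.
\end{proof}

\subsection{Dependence on the period}
All our metric measure spaces $(X,d,m)$ are compact limits of $4n$-manifolds with $\mathrm{Ric}\geq0$, and $m$ is a probability measure. The mean distance $D=\iint d$ is comparable to the diameter. We set
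$$\dd(X,X')=\inf\iint\left|\frac dD-\frac{d'}{D'}\right|,$$
where the infimum is over all couplings of the measures. Since the spaces are uniformly doubling, $\dd$ metrizes measured Gromov-Hausdorff convergence after rescaling to unit diameter \cite{St,Me}. For $R>0$ let
$$w_R(x,y)=\frac{e^{-d(x,y)/R}}{\int e^{-d(x,\cdot)/R}dm},\qquad h(X,R)=-\int\log\left(\int e^{-d(x,y)/R}dm(y)\right)dm(x).$$
By doubling, $h(X,R)=-\int\log m(B(x,R))\,dm+O(1)$. If $X$ has dimension $k$, then $r^{-k}m(B(x,r))$ has a finite positive limit for almost all $x$ \cite{CC3,CN}. So dominated convergence gives
\begin{equation}\label{dim}
h(X,r)/\log(1/r)\to k\quad\text{as }r\to0.
\end{equation}
For two distances $d,d'$ on one probability space, with $w_R$ built from $d$, Jensen's inequality gives
\begin{equation}\label{jensen}
h(d',R)-h(d,R)\leq R^{-1}\iint w_R\,(d'-d).
\end{equation}
On a manifold with $\mathrm{Ric}\geq0$, let $\gamma_{xy}$ denote a minimal geodesic. Apply the segment inequality \cite{CC1} on balls of radius $kR$, for $k=1,2,\dots$, and absorb the polynomial factors from volume comparison in $e^{-k}$. This gives, for $\vp\geq0$,
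\begin{equation}\label{segment}
\iint w_R(x,y)\int_{\gamma_{xy}}\vp\ \lesssim R\int\vp\,dm,\qquad\int w_R(x,y)\,dm(x)\lesssim1.
\end{equation}
Taking $R=\diam X$ gives the unweighted inequality. For earlier uses of it on Calabi-Yau manifolds see \cite{LT}. We write $D(P)$, $h(P,R)$ and $\dd(P,P')$ for the quantities attached to the metrics with periods $P$ and $P'$.

\begin{lemma}\label{lip}
For all $P,P'\in\Gr^\circ$ and $R>0$ we have
$$\dd(P,P')+|\log(D(P)/D(P'))|+|h(P,R)-h(P',R)|\lesssim\dist(P,P').$$
In particular, these spaces and functions extend continuously to $\Gr$.
\end{lemma}
\begin{proof}
Let $\omega_s$ be Ricci-flat K\"ahler forms for a fixed complex structure, with $q(\omega_s)=1$. Their volume forms agree, so $\dot\omega_s$ is closed and primitive, hence harmonic. Its $L^2(m)$ norm is therefore a constant times the speed of the period. Since $|\dot d_s(x,y)|\lesssim\int_{\gamma_{xy}}|\dot\omega_s|$ almost everywhere, \eqref{segment} bounds the rate of change of all three quantities by this speed. The moves of this type for the three complex structures $I,J,K$ give an orthogonal decomposition of $T_P\Gr$. So the estimate holds locally on $\Gr^\circ$, with a uniform constant. It holds globally because the complement has codimension $3$.
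\end{proof}

\subsection{Three propositions}
Fix a boundary point. Choose a basis $e_1,\dots,e_{\dim W}$ of $W\cap\Lambda$ adapted to its flag, and a dual basis $e_j^*$ of a rational isotropic complement to $W^\perp$. This splits the flag and lifts the boundary data to a plane $P_0\in\Gr$. Let $A$ be the group which acts by positive scalars on the graded pieces, inversely on their duals, and trivially on $W^\perp/W$.

By reduction theory \cite{BJ}, a sequence converging to the boundary point has a subsequence of the form $\nu_ia_ik_iP_0$ modulo $\Gamma$. Here $\nu_i$ is bounded in the unipotent radical of the stabilizer of the flag, $k_i\to1$ in the Levi subgroup, and $a_i\in A$ \emph{tends to infinity}, meaning that all simple roots do. Conjugation by $a_i$ contracts $\nu_i$, so the distance from this point to $a_iP_0$ tends to zero. By Lemma \ref{lip}, Theorem \ref{main} thus reduces to the following statement:
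\begin{equation}\label{goal}
\text{the spaces with periods $aP_0$ converge for $\dd$ as $a\in A$ tends to infinity.}
\end{equation}

Suppose that $\dim W\geq2$, and put $v_j(s)=(se_j+s^{-1}e_j^*)/\sqrt2$. For a positive unit vector $v$ orthogonal to $e_1,e_2,e_1^*,e_2^*$, let
$$Q(a_1,a_2,v)=\langle v_1(a_1),v_2(a_2),v\rangle.$$
The $e_j$-flow of such a plane multiplies $a_j$ by $\lambda$. If $\dim W=2$, we take the fixed $v$ given by $P_0$ and set $a_3=1$. If $\dim W=3$, we take $v=v_3(a_3)$. The planes in \eqref{goal} lie in a Siegel set
$$\mathfrak S=\{\nu\,Q(a_1,a_2,v)\ :\ a_1\gtrsim a_2\gtrsim a_3\gtrsim1\},$$
where $\nu$ runs over a compact subset of the unipotent radical of the stabilizer of $\langle e_1\rangle\subset\langle e_1,e_2\rangle$. On $\mathfrak S$ the Hodge norm is uniformly equivalent to that of $Q(a_1,a_2,v)$. So $|e_j|\approx1/a_j$, and the unit vectors $e_j^+/|e_j|$ are uniformly independent. Put
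$$l_j^2=a_1a_2a_3/a_j^2.$$
We will see that $l_j$ bounds the size of the fibers of the fibration defined by $e_j$. Below, $\Psi(\eta)$ denotes a function which tends to $0$ with $\eta$, and which is uniform on $\mathfrak S$.

\begin{proposition}\label{flow}
Let $P\in\mathfrak S$ and $j\leq\dim W$, with $a_j$ sufficiently large, and let $P_\lambda$ be the $e_j$-flow. Then $D(P)^2\gtrsim a_j$. If $\eta=l_j/D(P)+1/a_j$ is small, then for all $\lambda\geq1$
\begin{equation}\label{flow1}
\dd(P,P_\lambda)+\left|\log\frac{D(P_\lambda)^2}{\lambda D(P)^2}\right|\leq\Psi(\eta).
\end{equation}
Moreover, for all $R\geq l_j$,
\begin{equation}\label{flow2}
h(P_\lambda,\sqrt\lambda R)\geq h(P,R)-C,\qquad h(P,R)\geq n\log(a_j/R^2)-C.
\end{equation}
\end{proposition}

\begin{proposition}\label{upper}
Let $X$ be the limit of a sequence in $\mathfrak S$ with $a_2\to\infty$. If $l_2/D\to0$, then $\dim X\leq n$. If $l_1/D\to0$ and $D^2\lesssim a_1$, then $\dim X=2n$.
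\end{proposition}

\begin{proposition}\label{flat}
Let $J=\{3\}$, and let $g_t$ be the metric with period $a(t)P_0$, where $a(t)$ multiplies $W$ by $t$. Suppose that $D(g_t)^2\lesssim t$. Then the limits of $(M,g_t/t)$ along sequences $t\to\infty$ are flat orbifolds of dimension $3n$, with their normalized volume measures, and there are at most countably many of them.
\end{proposition}

\subsection{Proof of Theorems \ref{main} and \ref{strata}}
If $J=\{1\}$, then $aP_0$ is an $e_1$-flow. Change $\omega$ to a general class orthogonal to $\Omega$. This amounts to applying an element of the unipotent radical and reparametrizing, so the new flow is asymptotic to the old one. By the proof of Lemma \ref{nef}, the new flow eventually lies in $\Gr^\circ$ and shrinks the fibers of a fixed Lagrangian fibration. So \eqref{goal} and (a) follow from \cite{TZ}, in the form of Propositions \ref{base} and \ref{distances} below. From now on $\dim W\geq2$.

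\smallskip\noindent{\bf Step 1. The spaces $X(v)$.} Let $S_1\geq S_2\geq s$, with $s/a_3$ large. We reach $Q(S_1,S_2,v)$ from $Q(s,s,v)$ by the $e_1$-flow to $Q(S_1,s,v)$, followed by the $e_2$-flow. Since $D^2\gtrsim a_1$, at both starting points $\eta\lesssim(a_3/s)^{1/2}$. By \eqref{flow1}, the metrics with periods $Q(S_1,S_2,v)$, divided by $S_1S_2$, converge as $S_1\geq S_2\to\infty$. Call the limit $X(v)$, and its mean distance $D_\infty(v)>0$. We also get
\begin{equation}\label{diag}
\dd(Q(s,s,v),X(v))\leq\Psi(a_3/s).
\end{equation}
Apply \eqref{flow2} along the same path, starting from $R=\sqrt{a_3}$, and put $r=a_3/s$. This gives, for all small $r$,
\begin{equation}\label{lower}
h(X(v),r/\sqrt{a_3})\geq n\log(1/r)-C.
\end{equation}

\smallskip\noindent{\bf Step 2. General points of $\mathfrak S$.} Let $P=\nu Q(a_1,a_2,v)$, and suppose that $\eta=l_2/D+1/a_2$ is small. We claim that
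\begin{equation}\label{general}
\dd(P,X(v))+\left|\log\frac{D(P)^2}{a_1a_2D_\infty(v)^2}\right|\leq\Psi(\eta).
\end{equation}
Write $\nu=\nu_1\nu_2$, where $\nu_1$ is in the unipotent radical of the stabilizer of $e_1$, and $\nu_2$ fixes $e_1$ and $e_1^*$. Since $l_1\lesssim l_2$, \eqref{flow1} applies to the $e_1$-flow of $P$, which is asymptotic to $\nu_2Q(\lambda a_1,a_2,v)$. Along it both $l_2^2$ and $D^2$ grow like $\lambda$. So \eqref{flow1} also applies to the $e_2$-flow $\nu_2Q(\lambda a_1,\lambda'a_2,v)$. This approaches $Q(\lambda a_1,\lambda'a_2,v)$ as $\lambda'\to\infty$, uniformly in $\lambda$. Letting $\lambda\gg\lambda'\to\infty$ proves \eqref{general}.

We always have $\eta\lesssim(a_3/a_2)^{1/2}$. If $\dim W=2$, this tends to zero, so \eqref{goal} holds with limit $X(v)$. Its dimension is at most $n$ by Proposition \ref{upper}, and at least $n$ by \eqref{dim} and \eqref{lower}. This proves (b).

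\smallskip\noindent{\bf Step 3. The two kinds.} Let $\dim W=3$, and put $\kappa(t)=tD_\infty(v_3(t))^2$. Then
\begin{equation}\label{size}
D(P)^2\approx\kappa(a_3)\,a_1a_2/a_3\quad\text{on }\mathfrak S.
\end{equation}
Indeed, this follows from \eqref{general} when $a_2/a_3$ is large, and then from Lemma \ref{lip} in general. We say that $W$ is of the first kind if $\kappa$ is bounded, and of the second kind otherwise. By \eqref{size} with $a_1=a_2=a_3$, this depends only on $W$.

For the $e_3$-flow of $Q(S,S,v_3(t))$ with $S\gg t$, we have $\eta\approx\kappa(t)^{-1/2}+1/t$. When this is small, \eqref{flow1} gives, after letting $S\to\infty$,
$$\dd\big(X(v_3(t)),X(v_3(\lambda t))\big)+\left|\log\frac{\kappa(\lambda t)}{\lambda^2\kappa(t)}\right|\leq\Psi(\eta)\quad\text{for all }\lambda\geq1.$$
If $W$ is of the second kind, it follows that $\kappa(t)\approx t^2$, and that $X(v_3(t))$ converges to a space $X_W$. By \eqref{size} we then have $l_2/D\approx1/a_2$. So \eqref{general} shows that every sequence in $\mathfrak S$ with $a_3\to\infty$ converges to $X_W$. This includes the sequences with $J=\{3\}$, so $X_W$ does not depend on the flag inside $W$. By Proposition \ref{upper}, $\dim X_W\leq n$.

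\smallskip\noindent{\bf Step 4. The first kind.} If $J=\{3\}$, then Proposition \ref{flat} applies by \eqref{size}. The spaces $(M,g_t/t)$ form a continuous precompact curve, so their set of limit points is connected. Being countable, it is a single point. This proves \eqref{goal} for $J=\{3\}$ and every $P_0$.

If $J=\{1,3\}$, then $aP_0$ lies on the $e_1$-flow of the point with the same $a_2,a_3$ and with $a_1=Ka_2$. There $\eta\lesssim1/K+1/a_2$, so the two spaces are within $\Psi(1/K)+o(1)$ of each other. If $2\in J$, then by \eqref{general} and \eqref{diag} the space with period $aP_0$ is within $\Psi(1/K)+o(1)$ of the one with period $Q(Ka_3,Ka_3,v_3(a_3))$. In both cases, for fixed $K$ the comparison spaces lie on a ray with $J=\{3\}$, and so converge to a flat orbifold $X_K$. Letting $K\to\infty$ proves \eqref{goal}, with limit $X=\lim X_K$.

Each $X_K$ is the quotient of a flat $3n$-torus by a group of bounded order. These tori have bounded diameter, so a subsequence converges equivariantly to a flat torus. Hence $X$ is a flat orbifold. For $J=\{1,3\}$ its dimension is $2n$, by Proposition \ref{upper} and \eqref{size}. For $2\in J$ its dimension is at most $n$ by Proposition \ref{upper}. It is at least $n$ by \eqref{dim} and \eqref{lower}, because $\sqrt{a_3}D_\infty(v)=\sqrt{\kappa(a_3)}$ is bounded. This completes the proof. \qed

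\section{Metrics on Lagrangian fibrations}\label{sectfib}
Let $f:M\to B=\CP^n$ be a Lagrangian fibration as in Theorem \ref{syz}. Let $\omega$ be a Ricci-flat K\"ahler form with $q(\omega)=1$, let $\Omega=\omega_J+i\omega_K$, and put $\ve=q(e,\omega)=|e|$. We write $B^\circ$ for the set of regular values, $M^\circ=f^{-1}(B^\circ)$, $F_b$ for the fibers, and $\mu=f_*m$. We normalize $dd^c$ so that $\omega_\FS=dd^c\log|z|^2$ represents $c_1(\mathcal O(1))$.

A class $\alpha$ restricts to $F_b$ as $q(\alpha,e)$ times a fixed rational class (see \cite{HM}). Since $e$ is primitive, a bounded multiple of that class is an integral polarization, and its degree is bounded by the Fujiki relation. So only finitely many polarization types occur. Let $\omega_0$ be the flat metric in this rational class, and put
$$\rho(b)=\diam(F_b,\omega_0)^2,\qquad Z=\ve\int_B\rho\,d\mu,\qquad V=\int_{F_b}\omega^n.$$

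\subsection{Averaging over the fibers}
The Hamiltonian flows of holomorphic functions on $B$ identify $F_b$ with a torsor over $T_b^*B/\Lambda_b$, where $\Lambda_b$ is a lattice. The real combinations, with constant coefficients, of local sections of this lattice bundle are closed holomorphic $1$-forms. Hence, locally over $B^\circ$, a real $2n$-torus acts on $M^\circ$ by translations which preserve the complex structure, $\Omega$ and $m$. Averaging over it is a globally defined operator $\E$. We put $\bar\omega=\E\omega$. This is a K\"ahler form on $M^\circ$, equal to $\ve\omega_0$ on the fibers.

For $x\in F_b$ consider the Hermitian form $A_x(\xi)=|f^*\xi|^2_x$ on $T_b^*B$. Since $g$ is hyperk\"ahler, $A$ is also the matrix of $\omega|_{F_b}$ in a translation-invariant frame. Therefore $\E A$ is the flat metric of the fiber, and
$$\chi=(\E A)^{-1}$$
is the special K\"ahler metric of the fibration \cite{Fr}. Along the $e$-flow, $\chi$ is multiplied by $\lambda$ and $Z$ is divided by $\lambda$.

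\begin{proposition}[Tosatti-Zhang]\label{base}
The form $\chi$ has continuous potentials on $B$, $\mathrm{Ric}(\chi)\geq0$ on $B^\circ$, and $\mu$ is proportional to $\chi^n$. The completion of $(B^\circ,\chi,\mu)$ is homeomorphic to $B$, and is a measured limit of hyperk\"ahler metrics. Almost every pair of points is joined by a minimal geodesic which lies in $B^\circ$.
\end{proposition}

For projective $M$ this is \cite[Theorem 1.2 and the proof of Theorem 2.1]{TZ}. A degenerate twistor deformation does not change $\chi$, so it holds in general. In particular the Bishop and Bishop-Gromov inequalities in real dimension $2n$, and \eqref{segment}, hold on $(B,\chi)$.

Let $H$ be the $\bar\omega$-orthogonal complement of the fibers. Since $\bar\omega$ is invariant, its restriction to $H$ is the pullback of a positive form $\bar\chi$ on $B^\circ$. Put $\omega_\SF=\bar\omega-f^*(\bar\chi-\chi)$.

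\begin{lemma}\label{average}
\begin{itemize}
\item[(a)] We have $f_*(\omega^{n+1})=(n+1)V\chi$, $f_*(\bar\omega^{n+1})=(n+1)V\bar\chi$, $\bar\chi\geq\chi$, and $[\chi]=[\omega_\FS]/2\ve$.
\item[(b)] There is a function $\vp$ on $M^\circ$ with $\omega=\bar\omega+dd^c\vp$ and $\E\vp=0$.
\item[(c)] $H$ is integrable and Lagrangian for $\Omega$. The pair $(\omega_\SF,\Omega)$ is a hyperk\"ahler structure, locally isomorphic to the semi-flat structure on $T^*B^\circ$ of \cite{Fr}.
\end{itemize}
\end{lemma}
\begin{proof}
(a) On the $\omega$-orthogonal complement of a fiber, $\omega$ equals $A^{-1}$. So the fiber integral of $\omega^{n+1}$ is $(n+1)V\,\E(\det A\cdot A^{-1})/\det\E A$. The forms $\omega$ and $\bar\omega$ are cohomologous on the fiber, so their $(n-1)$st powers have the same integrals against constant $(1,1)$-forms. This says that $\E(\operatorname{adj}A)=\operatorname{adj}(\E A)$, and the first formula follows. The second is immediate. Any lift of a vector $\xi\in TB$ has squared length at least $A^{-1}(\xi)$, so $\bar\chi\geq\E(A^{-1})\geq(\E A)^{-1}$. Finally, the Fujiki relation gives $\int\omega^{n+1}e^{n-1}=\frac{n+1}{2\ve}\int\omega^ne^n$.

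(b) Over a small ball, the homotopy formula for the torus action gives $\omega-\bar\omega=d\gamma$, and we may arrange that $\E\gamma=0$. The form $\gamma^{0,1}$ is $\bar\partial$-closed, and its class vanishes on every fiber. Since $R^1f_*\mathcal O$ is locally free, it is $\bar\partial$-exact. So $\omega-\bar\omega=dd^c\vp$. Averaging gives $dd^c\E\vp=0$, so we may assume that $\E\vp=0$. This determines $\vp$ on each fiber, so it is globally defined.

(c) By (a), $\bar\chi$ is closed. So $\bar\omega-f^*\bar\chi$ is closed, and its kernel $H$ is integrable. The restriction of $\Omega$ to $H$ is $V^{-1}f_*(\Omega\wedge\bar\omega^n)$. Now $f_*(\Omega\wedge\omega^n)=0$, because the $\omega$-orthogonal complement of a fiber is Lagrangian. By (b), the difference of these two fiber integrals is $dd^c$ of the fiber integral of a form of type $(n+1,n-1)$, which vanishes. Thus $H$ is Lagrangian. Taking a leaf of $H$ as the zero section gives the last assertion.
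\end{proof}

\subsection{The semi-flat estimate}
\begin{theorem}\label{semiflat}
Let $\lambda_1,\dots,\lambda_{2n}$ be the eigenvalues of $\omega$ with respect to $\omega_\SF$. Then
$$\int_M\sum_j(\lambda_j+\lambda_j^{-1}-2)\,dm=2\int_B\tr_\chi(\bar\chi-\chi)\,d\mu\leq C\ve^2,$$
where $C$ depends only on the deformation class of $M$.
\end{theorem}

We need two preparations. The first uses modular forms. Locally on $B^\circ$ there are special coordinates $w$ and a holomorphic period matrix $\tau$, and $f_*(\Omega\wedge\bar\Omega)^n$ is a constant times $\det\mathrm{Im}\,\tau\,|dw_1\wedge\dots\wedge dw_n|^2$. For each polarization type, fix Siegel cusp forms $\theta_\alpha$ of some weight $k$ without common zeros, which exist by the Baily-Borel theorem. Put $\Theta=(\det\mathrm{Im}\,\tau)^k\sum|\theta_\alpha(\tau)|^2$. On a Siegel set we have $\rho\approx\tr\mathrm{Im}\,\tau$, and cusp forms decay exponentially in this quantity \cite{Kl}. Therefore
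\begin{equation}\label{cusp}
0<\Theta\leq Ce^{-c\rho}.
\end{equation}
Define
$$\psi=-\log\frac{f_*(\Omega\wedge\bar\Omega)^n}{\omega_\FS^n},\qquad\psi_1=\psi+\frac1k\log\Theta.$$
Up to pluriharmonic terms and the potential of $(n+1)\omega_\FS$, these functions equal $-\log\det\mathrm{Im}\,\tau$ and $\frac1k\log\sum|\theta_\alpha|^2$. So both are $(n+1)\omega_\FS$-psh on $B^\circ$. They are bounded above, because $f^*\omega_\FS^n\wedge\omega^n$ is bounded by a multiple of $\omega^{2n}$. Hence they extend to $(n+1)\omega_\FS$-psh functions on $B$. In a holomorphic family of fibrations, the same argument shows that they are jointly psh.

The second preparation is an inequality on the fibers. It is modelled on the Skoda estimates of Li \cite{Li}.

\begin{lemma}\label{torus}
Let $\omega_1=\omega_0+dd^c\vp$ be a K\"ahler form on $F_b$, with $\int\vp\,\omega_0^n=0$, and let $\sigma_0,\sigma_1$ be the two normalized volume measures. Then
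$$-\int\vp\,d\sigma_1\leq C\left(1+\rho+\int\log\frac{d\sigma_1}{d\sigma_0}\,d\sigma_1\right).$$
\end{lemma}
\begin{proof}
After an isogeny of bounded degree and a bounded rescaling, we may assume that $F_b=\C^n/(\Z^n+\tau\Z^n)$ with $\tau$ Siegel reduced, and that $\vp+y^TY^{-1}y$ is psh. Here $Y=\mathrm{Im}\,\tau$ and $z=x+iy$. Reducedness means in particular that $Y=U^T\mathrm{diag}(y_1,\dots,y_n)U$, where $U$ is bounded, upper triangular and unipotent, and $1\lesssim y_1\lesssim\dots\lesssim y_n\approx\rho$.

Lift $\vp$ to the cylinder $\C^n/\Z^n$, and let $\hat\vp(y)$ be its average in $x$. Then $\hat\vp$ is $Y\Z^n$-periodic with mean zero, and $\hat\vp+y^TY^{-1}y$ is convex. Using convexity along the columns of $Y$ and their negatives, we get $|(Y\nabla\hat\vp)_j|\leq Y_{jj}\approx y_j$. By the shape of $Y$ this gives $|\nabla\hat\vp|\lesssim1$, and so $|\hat\vp|\lesssim\rho$.

For the Euclidean Laplacian we have $\Delta\vp\geq-C$. The integral of $\Delta\vp$ over a slab $\{|y-y_0|\leq1\}$ equals that of $\Delta\hat\vp$, which is bounded. So $\Delta\vp$ is bounded in the norm $\sup_{y_0}\|\cdot\|_{L^1(|y-y_0|\leq1)}$. On functions with zero average in $x$, the heat semigroup $e^{t\Delta}$ of the cylinder decays exponentially in this norm. Therefore
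$$\vp-\hat\vp=-\int_0^\infty e^{t\Delta}\Delta(\vp-\hat\vp)\,dt$$
is also bounded in it. Skoda's uniform integrability theorem now gives $\alpha>0$ such that $e^{-\alpha(\vp-\hat\vp(y_0))}$ has bounded integral over each slab. Averaging over $y_0$, we get $\log\int e^{-\alpha\vp}d\sigma_0\lesssim1+\rho$. The lemma follows from Jensen's inequality for $\sigma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semiflat}]
Both metrics are hyperk\"ahler for the same $\Omega$, so the eigenvalues come in pairs $\lambda,\lambda^{-1}$. Also $\E\tr_{\omega_\SF}\omega=\tr_{\omega_\SF}\bar\omega=2n+\tr_\chi(\bar\chi-\chi)$. This proves the equality.

By Lemma \ref{average}, on $B^\circ$ we have
$$0\leq\bar\chi-\chi=dd^c\mathcal J,\qquad\mathcal J(b)=-\frac1{(n+1)V}\sum_{j=0}^n\int_{F_b}\vp\,\omega^j\wedge\bar\omega^{n-j}.$$
Thus the Aubin functional $\mathcal J$ of the fibers is psh on $B^\circ$. Integration by parts shows that $\mathcal J\leq-V^{-1}\int_{F_b}\vp\,\omega^n$. We apply Lemma \ref{torus} to $\vp/\ve$. Since $A$ is bounded with respect to $\omega_\FS$, on $F_b$ we have
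$$\log(\omega^n/\bar\omega^n)=\log(\det A/\det\E A)\leq-\psi+C'.$$
Here and below $C'$ may depend on $\omega$ and $f$. By \eqref{cusp} we have $\rho\lesssim C+\psi-\psi_1$. Since $-\psi$ and $\psi-\psi_1$ are both bounded below, we obtain
$$\mathcal J\leq-C_0\ve\psi_1+C',$$
where $C_0$ depends only on the deformation class.

The function $\mathcal J+C_0\ve\psi_1$ is therefore bounded above, and it is $(n+1)C_0\ve\omega_\FS$-psh on $B^\circ$. It extends to $B$, and defines a closed positive current $S$ in the class $(n+1)C_0\ve[\omega_\FS]$, with $S\geq\bar\chi-\chi$ on $B^\circ$. Since $\chi$ has bounded potentials,
$$\int_B\tr_\chi(\bar\chi-\chi)\,d\mu\leq\frac{n\int_BS\wedge\chi^{n-1}}{\int_B\chi^n}=2n(n+1)C_0\ve^2.\qedhere$$
\end{proof}

\subsection{Comparison of distances}
Write $d_M$ for the distance on $M$, and $d_B$ for the pullback to $M$ of the distance of $\chi$.

\begin{proposition}\label{distances}
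If $\ve\leq1$, then
\begin{gather}
\iint(d_B-d_M)_+\lesssim\ve D(M),\qquad\iint|d_M-d_B|\lesssim\ve D(M)+Z^{1/2},\label{dist1}\\
|h(M,R)-h(B,R)|\lesssim\ve+Z^{1/2}/R.\label{dist2}
\end{gather}
\end{proposition}
\begin{proof}
The map $f$ is a Riemannian submersion for $\omega_\SF$. So Theorem \ref{semiflat} shows that its operator norm satisfies $\int(|df|-1)_+\,dm\lesssim\ve$. For almost all $x,y$ the geodesic $\gamma_{xy}$ lies in $M^\circ$, and then
\begin{equation}\label{one}
d_B(x,y)-d_M(x,y)\leq\int_{\gamma_{xy}}(|df|-1)_+.
\end{equation}

Conversely, let $\gamma\subset B^\circ$ be a minimal geodesic from $b$ to $b'$. Its lifts tangent to $H$ are the translates of a single lift. By Cauchy-Schwarz their average $g$-length is at most the $\bar\chi$-length of $\gamma$. In the same way, by translating flat segments, we see that
\begin{equation}\label{fiber}
\text{the average of $d_M$ over $F_{b'}\times F_{b'}$ is at most }(\ve\rho(b'))^{1/2}.
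\end{equation}
Hence the average of $d_M-d_B$ over $F_b\times F_{b'}$ is at most
\begin{equation}\label{two}
\int_\gamma\tr_\chi(\bar\chi-\chi)+(\ve\rho(b'))^{1/2}.
\end{equation}
We integrate \eqref{one} and \eqref{two} using \eqref{segment}, on $M$ and on $B$ respectively, and apply Theorem \ref{semiflat}. Without weights this gives \eqref{dist1}. With the weights $w_R$, and \eqref{jensen}, it gives \eqref{dist2}.
\end{proof}

\subsection{The size of the fibers}
When $P\in\Gr^\circ$ and $|e_j|<\ve_0$, let $Z_j(P)$ be the quantity $Z$ of the fibration $f_j$ defined by $e_j$.

\begin{proposition}\label{fibers}
Let $P\in\mathfrak S$ and $j\leq\dim W$, with $a_j$ sufficiently large. The average of $Z_j$ over the unit ball around $P$ in $\Gr$ is $\lesssim l_j^2$. Moreover, there is a fixed $d_0$ such that, for almost every period, the critical values of $f_j$ lie in a hypersurface of degree $d_0$.
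\end{proposition}
\begin{proof}
Put $e=e_j$. Let $\mathcal T_e$ be the space of marked complex structures for which $e$ is nef. It is connected \cite{SV2}. By \cite{Ma}, it is covered by charts $S$ over which the fibrations form a holomorphic family with base $\CP^n\times S$. The period map from $\mathcal T_e$ to a component of the period domain of $e^\perp$ is a local isomorphism. It is injective over very general points by the Torelli theorem, and it is surjective by Lemma \ref{nef}.

Let $\mathcal I$ be the ideal of the critical values in $\CP^n\times S$. The generic rank of the direct image of $\mathcal I(d_0)$ on $S$ does not depend on the chart, and it is positive for large $d_0$. This proves the last assertion.

For $0<\vartheta<1$ and a holomorphic symplectic form $\Omega$, consider
$$\mathcal G(\Omega)=-\log\int_B\Theta^{-\vartheta/k}f_*(\Omega\wedge\bar\Omega)^n=-\log\int_Be^{-(1-\vartheta)\psi-\vartheta\psi_1}\omega_\FS^n.$$
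The exponent is a jointly psh weight on $-K_B$. So $\mathcal G$ is psh in each chart, by Berndtsson's theorem \cite{Ber,BP}. The density $e^{-\psi}$ lies in $L^p$ for some $p>1$ (see \cite{TZ,STZ}), so we may fix $\vartheta$ so small that $\mathcal G\not\equiv-\infty$. Two psh functions which agree almost everywhere are equal, so $\mathcal G$ depends only on the class of $\Omega$. By \eqref{cusp} and Jensen's inequality,
\begin{equation}\label{G}
c\int_B\rho\,d\mu\leq C-\mathcal G(\Omega)-n\log q(\Omega,\bar\Omega).
\end{equation}
In particular $\mathcal G$ is bounded above on each complex line $\Omega+\C e$, hence constant on it.

Let $e'=e_2$ if $j=1$, and $e'=e_1$ otherwise. Let $a'$ be the parameter of $e'$, and let $a''$ be the remaining one of $a_1,a_2,a_3$. Note that $a''\lesssim a'$. Let $K$ be the orthogonal complement of $e,e'$ and their duals. Normalize $q(\Omega,e')=1$. Then $\Omega$ modulo $e$ is determined by its component $x+iy\in K_\C$, where $y$ lies in a positive cone. The function $\mathcal G$ is psh on this tube domain. The transvections $u_\xi=\exp(e'\wedge\xi)$, for $\xi\in K_\R$, act on the tube by translations in $x$, and a lattice of them lies in $\Gamma$. So $\mathcal G$ is periodic in $x$, and its average in $x$ is a finite convex function of $y$. Such a function lies above an affine function. By \eqref{G}, whenever $q(y)\gtrsim1$,
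\begin{equation}\label{linear}
\text{the average in $x$ of $\int_B\rho\,d\mu$ is}\ \lesssim1+|y|.
\end{equation}

Now let $P'$ be at bounded distance from $P$. The vectors $e^+,e'^+$ are uniformly independent, so $\|\Omega\|\approx a'$ and $q(y)\approx a'^2$. Fixed vectors of $K$ have Hodge norm $\lesssim a''$, so $|y|\lesssim a'a''$. By \eqref{linear}, the average of $Z_j(u_\xi P')$ over $\xi$ in a fundamental domain is $\lesssim a'a''/a_j=l_j^2$. These $u_\xi$ preserve the volume of $\Gr$, and move $P$ by a distance $\lesssim\|e'\|\|\xi\|\lesssim a''/a'\lesssim1$. So for a fixed large $R$, each $u_\xi B(P,R)$ contains $B(P,1)$. Integrating over $P'\in B(P,R)$ proves the proposition.
\end{proof}

\subsection{Proofs of Propositions \ref{flow} and \ref{upper}}
\begin{proof}[Proof of Proposition \ref{flow}]
Let $N=\dim\Gr$ and $0<\delta\leq1$. By Proposition \ref{fibers}, there is $P'\in\Gr^\circ$ within distance $\delta$ of $P$ with $Z_j(P')\lesssim\delta^{-N}l_j^2$. Then $P'_\lambda$ is within $\delta$ of $P_\lambda$ for all $\lambda$. The bases of $P'$ and $P'_\lambda$ are $(B,\chi)$ and $(B,\lambda\chi)$, and $\vol(B,\chi)\approx a_j^n$. Bishop's inequality gives
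$$D(B,\chi)^2\gtrsim a_j,\qquad h(B,R)\geq n\log(a_j/R^2)-C.$$
Take $\delta=1$. The first inequality in \eqref{dist1} gives $D(P)^2\gtrsim a_j$, and \eqref{dist2} for $P'$ and $P'_\lambda$ gives \eqref{flow2}. Here we use Lemma \ref{lip} to pass from $P'$ to $P$. In the same way, \eqref{dist1} for $P'$ and $P'_\lambda$ bounds the left side of \eqref{flow1} by $C(\delta+\delta^{-N/2}\eta)$. We conclude by taking $\delta=\eta^{1/N}$.
\end{proof}

For $L$ in the twistor sphere let $\{\,,\}_L$ be the Poisson bracket of $\omega_L$, and put
$$\mathcal B_L(\vp,u,v)=\int_M\vp\,\{u,v\}_L\,dm.$$
This is a constant multiple of $\int\vp\,du\wedge dv\wedge\omega_L^{2n-1}$. By Stokes' theorem it is alternating in its three arguments. We will also use the following fact. If a subspace $E$ of a quaternionic Hermitian space of real dimension $4n$ is isotropic for all three symplectic forms, then $E,IE,JE,KE$ are mutually orthogonal, and so $\dim E\leq n$.

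\begin{proof}[Proof of Proposition \ref{upper}]
Suppose that $l_j/D\to0$. By Proposition \ref{fibers}, we can move the periods by a distance tending slowly to zero and arrange that $Z_j/D^2\to0$. This does not change $X$. We rescale to unit diameter.

Under the second hypothesis, \eqref{dist1} shows that $X$ is the limit of the bases of $f_1$, whose volumes are $\gtrsim1$. By volume comparison $m(B(x,r))\approx r^{2n}$ on $X$, so $\dim X=2n$.

Under the first hypothesis we may arrange the above for both $j=1$ and $j=2$, since $l_1\lesssim l_2$. Let $\vp,u,v$ be bounded and uniformly Lipschitz functions on $M$, and let $\E$ be the averaging operator of $f_j$. By \eqref{fiber}, $u-\E u$ and $v-\E v$ tend to zero in $L^2$. Differentiating $\E u$ along $H$ gives $|d\E u|_\chi^2\lesssim\tr_\chi\bar\chi$. Since $\E A=\chi^{-1}$, Theorem \ref{semiflat} gives
$$\int_M|d\E u|_g^2\,dm=\int_B|d\E u|_\chi^2\,d\mu\lesssim1.$$
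The set $M\setminus M^\circ$ is analytic, so $\E u$ and $\E v$ lie in $W^{1,2}(M)$. If $L\perp I_{e_j}$, then the fibers are Lagrangian for $\omega_L$, so $\{\E u,\E v\}_L=0$. Therefore
$$\mathcal B_L(\vp,u,v)=\mathcal B_L(u-\E u,v,\vp)+\mathcal B_L(v-\E v,\vp,\E u)\to0.$$
As $I_{e_1}$ and $I_{e_2}$ are uniformly independent, this holds for every $L$.

Let $k=\dim X$, and let $x\in X$ have tangent cone $\R^k$. By \cite{CC1,CC3}, given $\delta>0$ there is $r>0$ with the following property. On balls of radius $4r$ converging to $B(x,4r)$ there are harmonic functions $b_1,\dots,b_k$ with bounded gradients, such that the averages of $|\langle\nabla b_\alpha,\nabla b_\beta\rangle-\delta_{\alpha\beta}|$ and of $r^2|\nabla^2b_\alpha|^2$ are at most $\delta$. Since $\omega_L$ is parallel, the Poincar\'e inequality shows that $\{b_\alpha,b_\beta\}_L$ is $\Psi(\delta)$-close to a constant, on average, on the ball of radius $r$. Testing against a bump function shows that this constant is at most $\Psi(\delta)+o(1)$. So at some point the $4k$ vectors $\nabla b_\alpha,I\nabla b_\alpha,J\nabla b_\alpha,K\nabla b_\alpha$ are almost orthonormal. Hence $k\leq n$.
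\end{proof}

\section{Special K\"ahler geometry and flat limits}\label{sectflat}
In this section we prove Proposition \ref{flat}. Fix a sequence $t_i\to\infty$ and a small $\delta>0$. By Proposition \ref{fibers}, we can move each $a(t_i)P_0$ by at most $\delta$ so that, for $j=1,2,3$, we have $Z_j\leq C_\delta t_i$ and the critical values of $f_j$ lie in a hypersurface of degree $d_0$. We divide the resulting metrics by $t_i$ and call the manifolds $M_i$. Their diameters are $\lesssim1$. We pass to subsequences freely, and let $X^\delta$ be the limit.

We identify the periods with $\R^3$ by orthonormal frames. We may assume that $t_iq(e_j,\omega_L)$ converges to an invertible $3\times3$ matrix $\mathsf M^\delta$. With frames chosen close to the natural ones, $\mathsf M^\delta$ is within $C\delta$ of a matrix $\mathsf M$ which depends only on $P_0$. In particular the $I_{e_j}$ converge to independent vectors $I_j\in\R^3$. In the next two subsections we work with one fibration $f=f_j$.

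\subsection{Limits of the bases}
The rescaled bases $B_i$ have volume $\approx1$, and diameter $\lesssim1$ by \eqref{dist1}. Let $s$ be a section of $\mathcal O(d_0)$ which vanishes at the critical values. We use the Hermitian metric whose curvature is a multiple of $\chi$, and normalize $\sup|s|=1$. The function $u=\max(\log|s|^2,-2L)$ satisfies $dd^cu\geq-C\chi$, so integration by parts gives $\int|\nabla u|^2\lesssim L$. Thus
\begin{equation}\label{cutoff}
\zeta_L=\min(1,2+u/L)\quad\text{satisfies}\quad\int|\nabla\zeta_L|^2d\mu\lesssim1/L.
\end{equation}
In particular $\{s=0\}$ has zero capacity.

We claim that $|s|$ is uniformly Lipschitz. We argue as in \cite{DS} and \cite[\S2]{Sz}. Local holomorphic functions and local potentials of $\chi$ are bounded and have bounded Laplacian, so they are locally Lipschitz \cite{Ji}. Hence $|\nabla s|$ is bounded on each $B_i$. The Bochner formula gives $\Delta|\nabla s|\geq-C|\nabla s|$ on $B_i^\circ$, and this extends across a set of zero capacity. The mean value inequality now gives $\sup|\nabla s|\lesssim\|\nabla s\|_{L^2}\lesssim1$, as claimed.

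It follows that $\zeta_L=1$ on a ball of definite size. By \eqref{cutoff} and the Poincar\'e inequality, $\mu\{\zeta_L=0\}\lesssim1/L$. It also follows that the ball of radius $c|s(b)|$ around $b$ lies in $B_i^\circ$. On half of this ball the curvature is bounded, by the Schwarz lemma for the period map (cf. \cite{Lu}), and the volume is bounded below. The period matrices form a normal family there, modulo $Sp(2n,\R)$.

So $B_i$ converges to a space $B_\infty$, and $|s|$ converges to a Lipschitz function. On the open set $B_\infty^\circ$ where this function is positive, the special K\"ahler structures converge smoothly. This set has full measure, and the limits of the $\zeta_L$ are compactly supported in it and satisfy \eqref{cutoff}.

\subsection{Limits of the total spaces}
By the first inequality in \eqref{dist1}, the maps $f$ converge in measure to a $1$-Lipschitz, measure preserving map $\Pi:X^\delta\to B_\infty$. Put $N_j=\Pi^{-1}(B_\infty^\circ)$.

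Let $U\subset B_\infty^\circ$ be a small ball, identified with nearby subsets of the $B_i^\circ$. Using flat frames of $T^*U$ and a leaf of $H$, write $f^{-1}(U)=U\times\R^{2n}/\Lambda_i$. The lifts of the semi-flat structures to $U\times\R^{2n}$ converge smoothly to the semi-flat structure of the limit. The flat metrics on the fibers over $U$ are uniformly equivalent, so our bound on $Z_j$ bounds all their diameters. Hence $\Lambda_i$ converges to a closed cocompact subgroup $\Lambda_\infty\subset\R^{2n}$. Let $V_0$ be its identity component, and let $T^p=\R^{2n}/\Lambda_\infty$.

Each character of $T^p$ is a limit of characters of $\R^{2n}/\Lambda_i$. This gives maps $\pi_i:f^{-1}(U)\to U\times T^p$. The inverse of the K\"ahler form of a fiber pairs two of these characters to a bounded number. This number lies in $(t_i/\ve_i)\Z$, up to a bounded denominator, and so it vanishes for large $i$. Thus the annihilator of $V_0$ is isotropic, and $p\leq n$. We give $U\times T^p$ the quotient of the limit semi-flat metric.

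\begin{lemma}\label{local}
$\Pi^{-1}(U)$ is homeomorphic to $U\times T^p$ by a local isometry which respects the limit measures. The space $X^\delta$ is the metric completion of the Riemannian manifold $N_j$, and $X^\delta\setminus N_j$ has zero capacity.
\end{lemma}
\begin{proof}
By Theorem \ref{semiflat}, $g-g_\SF$ and $g^{-1}-g_\SF^{-1}$ tend to zero in $L^1$, with norms taken in $g_\SF$. So bounded $1$-Lipschitz functions on $M_i$, lifted to $U\times\R^{2n}$, subconverge in $L^2_{\rm loc}$ to $\Lambda_\infty$-invariant functions with gradient at most $1$. Apply this to the distance functions from a countable dense set. We obtain a locally $1$-Lipschitz map $\iota:U\times T^p\to X^\delta$ over $U$. It carries the limit measure to that of $\Pi^{-1}(U)$, so it is onto this set.

Conversely, let $u\in C_c^\infty(U\times T^p)$ with $|\nabla u|\leq1$. Then $(|\nabla(u\circ\pi_i)|-1)_+\to0$ in $L^1(M_i)$. By \eqref{segment}, the functions $u\circ\pi_i$ converge in measure to a $1$-Lipschitz function on $X^\delta$, whose composition with $\iota$ is $u$. So $\iota$ is injective and is a local isometry.

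The cutoffs $\zeta_L\circ\Pi$ show that $X^\delta\setminus N_j$ has zero capacity. Hence a bounded function on $N_j$ with gradient at most $1$ lies in $W^{1,2}(X^\delta)$. It is then $1$-Lipschitz on $X^\delta$, by the segment inequality on Ricci limit spaces \cite{CC3}. So the distance of $X^\delta$ restricts to the Riemannian distance of $N_j$.
\end{proof}

The three Poisson bivectors of the semi-flat structure descend to bivectors $\pi_L$ on $N_j$. They can be recovered without reference to $j$. Indeed, if $u_i,v_i$ are uniformly Lipschitz and converge to functions $u,v$ which are smooth on $N_j$, then
\begin{equation}\label{bracket}
\{u_i,v_i\}_L\to\pi_L(du,dv)\quad\text{weakly.}
\end{equation}
To see this, test against a function supported over $U$, and cut off $u,v$ away from its support. Since $\mathcal B_L$ is alternating, its limit does not change when we replace the arguments by bounded sequences with the same $L^2$ limits and with equi-integrable squared gradients. So we may use pullbacks under $\pi_i$. For these, \eqref{bracket} follows from Theorem \ref{semiflat}.

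\subsection{Flatness}
The sets $N_1,N_2,N_3$ are open and dense, and by \eqref{bracket} their bivectors agree on overlaps. At a point of $N_1\cap N_2$, let $H_1,H_2$ be the $2n$-dimensional spaces of covectors pulled back from the two bases. On $H_j$ we have $\pi_L=0$ for $L\perp I_j$. So $H_1\cap H_2$ is isotropic for all $L$. It is a subspace of the quaternionic cotangent space of $U\times\R^{2n}$, so it has dimension at most $n$. On the other hand its dimension is at least $4n-(2n+p)$. Hence $p=n$ everywhere.

Thus $V_0$ is a Lagrangian subspace of the space of flat $1$-forms on $U$. Choose special coordinates $w$ such that the forms $\mathrm{Re}\,dw_\alpha$ span $V_0$, and let $\tau$ be the corresponding period matrix. The quotient metric on $\R^{2n}/V_0$ is then $\mathrm{Im}\,\tau$. So the volume $\mathsf v$ of the fibers of $N_j\to B_\infty^\circ$ is locally a constant times $(\det\mathrm{Im}\,\tau)^{1/2}$. The matrix $\mathrm{Im}\,\tau$ is pluriharmonic and $\det^{1/n}$ is concave. Therefore $\mathsf v^{2/n}$ is a positive superharmonic function on $B_\infty^\circ$. This gives
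$$\int\zeta_L^2\,|\nabla\log\mathsf v^{2/n}|^2\leq4\int|\nabla\zeta_L|^2\to0,$$
so $\mathsf v$ is constant. Then $dd^c\log\det\mathrm{Im}\,\tau=0$, which forces $\tau$ to be constant.

It follows that $N_j$ is flat, that its measure is its normalized volume, and that the $\pi_L$ and the fibers are parallel. The subspace $V_0$ is isotropic for all three forms, so
\begin{equation}\label{model}
TN_j=IV_0\oplus JV_0\oplus KV_0\cong\R^3\otimes\R^n,\qquad\pi_L=(L\times\,\cdot\,)\otimes\mathrm{Id}.
\end{equation}
The tangent space to the fibers of $N_j$ is the kernel $I_j\otimes\R^n$ of $\pi_{I_j}$. So the fibers of the three fibrations span the tangent space.

\begin{lemma}\label{orbifold}
$X^\delta$ is a flat orbifold of dimension $3n$, whose volume is bounded below independently of $\delta$.
\end{lemma}
\begin{proof}
Let $N=N_1\cup N_2\cup N_3$. The closed subset $N\setminus N_j$ has zero capacity, so removing it changes neither the length metric of a covering of $N$ nor the holonomy group $G$. The group $G$ preserves a lattice in each of the three vertical spaces, so it is finite. Let $\tilde N\to N$ be the holonomy covering, and let $\tilde X$ be its completion. Then $\tilde X$ is compact and $X^\delta=\tilde X/G$.

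Over $N_j$, the parallel vector fields on $\tilde N$ which are tangent to the fibers are complete, because the fibers are compact. Their flows are isometries, and extend to $\tilde X$. Taking $j=1,2,3$, we see that the compact group of isometries of $\tilde X$ has an open orbit. This orbit is also closed, so it is all of $\tilde X$. Thus $\tilde X$ is a compact homogeneous flat manifold, that is, a torus.

The three fibers lift to subtori $T_1,T_2,T_3$ which generate $\tilde X$. Since the bases have volume $\approx1$, we have $\vol T_j\approx\vol X^\delta$. Hence
$$\vol X^\delta\leq\vol\tilde X\leq\vol T_1\,\vol T_2\,\vol T_3\lesssim(\vol X^\delta)^3.\qedhere$$
\end{proof}

\subsection{Integrality}
Embed $X^\delta$ in a Euclidean space by $G$-invariant trigonometric polynomials $u=(u^\alpha)$ on $\tilde X$. The image is semialgebraic, hence a neighborhood retract. So every class in $H^2(X^\delta,\Z)$ is the restriction of an integral class on a neighborhood, represented by a smooth closed form $\beta$. Approximate $u$ by smooth, uniformly Lipschitz maps $u_i$ on $M_i$.

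The class $c_i=[u_i^*\beta]$ lies in $\Lambda$. Before rescaling, $u_i^*\beta$ has pointwise norm $O(1/t_i)$, so $\|c_i\|=O(1/t_i)$. Therefore $c_i$ is an integral combination of $e_1,e_2,e_3$ with bounded coefficients. By the Fujiki relation, the average over $M_i$ of the contraction of $u_i^*\beta$ with the Poisson bivector of $L$ is $2n\,t_i\,q(c_i,\omega_L)$. By \eqref{bracket} this converges to the pairing of $[\beta]$ with the parallel bivector $\pi_L$. We conclude that
\begin{equation}\label{integral}
\text{the three bivectors }\tfrac1{2n}(\mathsf M^\delta)^{-1}(\pi_L)_L\text{ pair integrally with }H^2(X^\delta,\Z).
\end{equation}

\begin{proof}[Proof of Proposition \ref{flat}]
Let $X$ be the limit of $(M,g_{t_i}/t_i)$. By Lemma \ref{lip}, $X^\delta\to X$ as $\delta\to0$. The $X^\delta$ have bounded diameter, and their volumes are bounded below by Lemma \ref{orbifold}. By the theorems of Mahler and Bieberbach, along a subsequence their crystallographic groups are conjugate by affine maps which converge. So $X$ is a flat $3n$-orbifold $\tilde X/G$. It carries $G$-invariant parallel bivectors $\pi_L$ as in \eqref{model}, and they satisfy \eqref{integral} with the fixed matrix $\mathsf M$.

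Since $H^2(X,\mathbb Q)=H^2(\tilde X,\mathbb Q)^G$, the bivectors $\mathsf M^{-1}(\pi_L)_L$ are rational with respect to the lattice of $\tilde X$. There are thus only countably many possibilities for the triple $(\pi_1,\pi_2,\pi_3)$. This triple determines the metric. Indeed, by \eqref{model} the three kernels are mutually orthogonal. For $\xi\in\ker\pi_1$ there is a unique $\eta\in\ker\pi_2$ with $\pi_1\eta=\pi_2\xi$, and then $|\xi|^2=|\pi_3(\xi,\eta)|$. The same holds for the other two kernels. Finally, a flat torus has only countably many finite groups of isometries up to conjugacy. So there are only countably many possible $X$.
\end{proof}

\section{Application: collapsing to an interval}\label{sectint}
We now prove Theorem \ref{interval}. Write $n-1=\alpha+\beta$ with $d=\alpha-\beta\in\{0,1\}$, and let $(x,z)$ be affine coordinates on the Hirzebruch surface $\mathbb F_d$. The sections of $-2K_{\mathbb F_d}$ are the polynomials $\sum_{j=0}^4f_j(x)z^j$ with $\deg f_j\leq4+(2-j)d$. Fix a general such polynomial $F_1$, and a general $F_0=f_2+f_3z+f_4z^2$. For small $t\neq0$, the double cover
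$$S_t:\quad y^2=z^2F_0+tF_1$$
is a $K3$ surface, with holomorphic form $\Omega_t=dx\wedge dz/y$. Put $T=\log(1/|t|)$.

The curves $z=A(x)/B(x)$, with $\deg A\leq\alpha$ and $\deg B\leq\beta$, pull back to a complete linear system $\CP^n$ of curves $C$ of genus $n$. The associated Beauville-Mukai system \cite{Mu,Bea} is a manifold $M_t$ of $K3^{[n]}$ type, with a Lagrangian fibration over this $\CP^n$ whose general fibers are the Jacobians. The form $\Omega_t$ identifies the tangent space of the base with $H^0(C,K_C)$. Up to a constant factor, the special K\"ahler metric $\chi_t$ is the $L^2$ metric on this space. So if $\dot z$ is the variation of $A/B$, then
\begin{equation}\label{explicit}
\chi_t=\int_\C\frac{|\dot z/z|^2}{|F_0+tF_1/z^2|}\,|dx|^2.
\end{equation}
By Proposition \ref{base}, it is enough to show that the spaces $(\CP^n,\chi_t)$, rescaled to unit diameter, subconverge to an interval.

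\smallskip\noindent{\bf The total volume.} A pencil of curves sweeps out $S_t$ once, so the degree of $\chi_t$ is a constant times $\int_{S_t}|\Omega_t|^2$. Away from $z=0$ the branch curves converge to a smooth curve, and the contribution to this integral is bounded. Near $z=0$, after changing coordinates and dividing by a unit, $z^2F_0+tF_1$ is one of
$$z^2+t,\qquad z^2+tx,\qquad z^2x+t.$$
In each case the reciprocal of its modulus has integral $O(T)$ over a polydisc. Hence $\deg\chi_t\lesssim T$ and $\vol(\chi_t)\lesssim T^n$.

\smallskip\noindent{\bf A long neck.} Fix $n-1$ small disjoint closed discs in the $x$-line, which avoid the zeros of $f_2$, $f_4$, $f_3^2-4f_2f_4$ and $F_1(x,0)$. Let $\mathcal N\subset\CP^n$ be the set of curves
$$z=u\,\frac{\prod_{j\leq\alpha}(x-\zeta_j)}{\prod_{j>\alpha}(x-\zeta_j)},\qquad|t|^{1/4}\leq|u|\leq|t|^{1/8},$$
where $\zeta_j$ lies in the $j$th disc. We claim that on $\mathcal N$
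\begin{equation}\label{neck}
\chi_t\approx|d\log u|^2+T\sum_{j=1}^{n-1}|d\zeta_j|^2.
\end{equation}
Indeed, $\dot z/z=d\log u+\sum\pm d\zeta_j/(x-\zeta_j)$. Away from the $\zeta_j$, the denominator in \eqref{explicit} is a small perturbation of $|f_2(x)|$, and $f_2$ has degree four and simple zeros. So this region contributes $\approx|d\log u|^2+\sum|d\zeta_j|^2$. Near $\zeta_j$ the denominator is comparable to
$$|x-\zeta_j-r_1|\,|x-\zeta_j-r_2|\,/\,|x-\zeta_j|^2,\qquad|r_1|\approx|r_2|\approx|r_1-r_2|\approx r,$$
where $r=|t|^{1/2}/|u|$ for $j\leq\alpha$, and $r=|u|$ for $j>\alpha$. In both cases $\log(1/r)\approx T$. This region therefore contributes $\approx T|d\zeta_j|^2$, up to terms bounded by the previous contribution. This proves \eqref{neck}.

By \eqref{neck}, $\vol\mathcal N\approx T^n$. So $\mu(\mathcal N)\gtrsim1$ and $\deg\chi_t\approx T$. Moreover, $\mathcal N$ lies within distance $O(\sqrt T)$ of a curve of length $O(T)$, obtained by fixing the $\zeta_j$ and taking $u>0$.

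\smallskip\noindent{\bf The diameter.} Let $|A|,|B|$ be the Euclidean norms of the coefficient vectors, and put
$$\vp=\max\left(\log\frac{|A|^2}{|A|^2+|B|^2},\,-T\right).$$
This function is $\omega_\FS$-psh, with values in $[-T,0]$. Integrating by parts, we get $\int|\nabla\vp|^2d\mu\lesssim T/\deg\chi_t\lesssim1$. On $\mathcal N$ we have $\vp=\log|u|^2+O(1)$, so by \eqref{neck} the variance of $\vp$ is $\gtrsim T^2$. The Poincar\'e inequality gives $\diam(\chi_t)\gtrsim T$.

\begin{proof}[Proof of Theorem \ref{interval}]
Let $X$ be a limit of the spaces $(\CP^n,\chi_t)$, rescaled to unit diameter. By the above, $X$ contains a curve of finite length and positive measure. So $\dim X=1$, and $X$ is an interval or a circle \cite{KL}. It is a limit of the simply connected manifolds $M_t$, so it is an interval.

Since $n\geq2$, Theorem \ref{strata} shows that $X=X_W$ for some $W$ of the second kind. Choose a rational plane in $W$. The spaces $X(v_3(s))$ of section \ref{sectgh} are attached to boundary points which all have this plane as their flag. In the adjoint Satake compactification these boundary points are identified to a single point (cf. \cite[\S3]{OT}). If $\Phi$ extended continuously to that compactification, the $X(v_3(s))$ would all be isometric to each other, and hence to their limit $X_W$. This is impossible, because they have dimension $n$.
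\end{proof}

\end{document}
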